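\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bV}{\mathbf V}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\oOm}{\overline{\Omega}}
\newcommand{\pOm}{\partial\Omega}
\newcommand{\pS}{\partial\Sigma}
\newcommand{\hU}{\widehat U}
\newcommand{\hW}{\widehat W}
\newcommand{\ip}[2]{\langle #1, #2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\title[Embedded capillary disks and free boundary CMC surfaces]{Existence of embedded capillary disks and free boundary constant mean curvature surfaces in $\RR^3$}
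\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded, strictly mean convex domain in $\RR^3$ contains a properly embedded minimal disk meeting the boundary at any prescribed angle $\theta \neq \pi/2$. This extends the theorem of Gr\"uter and Jost to all contact angles. Previously, such disks were known to exist only as branched immersions, and only for almost every angle. We also prove that, for every $H > 0$, a strictly convex domain contains a properly embedded free boundary surface with constant mean curvature $H$, genus zero and at most three boundary components. This surface is a disk when $H$ is small. The surfaces come from a mountain pass argument with no topological constraint, and their topology is determined afterwards from the second variation.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Om \subseteq \RR^3$ be a bounded, connected open set with smooth boundary. We call $\pOm$ the wall, and write $N$, $\II$ and $H_{\pOm}$ for its outward unit normal, second fundamental form and mean curvature. The domain is \emph{strictly mean convex} if $H_{\pOm} > 0$ and \emph{strictly convex} if $\II > 0$. We look for surfaces in $\Om$ that have a prescribed constant mean curvature and meet the wall at a prescribed angle. Apart from minimal surfaces meeting the wall orthogonally, the known variational constructions give either branched immersed disks or surfaces of unknown topology. Our results give embeddedness and control of the topology at the same time, for every value of the parameter.

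\begin{thm}\label{thm:main-1}
Suppose $\Om$ is strictly mean convex. Then for every $\theta \in (0, \pi) \setminus \{\frac{\pi}{2}\}$ there is a smooth, properly embedded minimal disk in $\oOm$ which meets $\pOm$ at the constant angle $\theta$ and has Morse index at most $1$.
\end{thm}

For $\theta = \pi/2$, an embedded minimal disk was found by Gr\"uter and Jost~\cite{GJ} in convex bodies, and recently by Sarnataro, Stryker, Wang and Zhou~\cite{SSWZ} in mean convex three-balls. For the other angles, the best result so far is due to Cheng~\cite{Cheng2}, whose disks may have branch points and self-intersections and are obtained for almost every $\theta$. Our second result keeps the right angle and prescribes the mean curvature.

\begin{thm}\label{thm:main-2}
Suppose $\Om$ is strictly convex. Then for every $H > 0$ there is a smooth, connected, properly embedded surface $\Sigma \subseteq \oOm$ with non-empty boundary which has constant mean curvature $H$, meets $\pOm$ orthogonally and has Morse index $1$. It has genus zero and at most three boundary components, and the region on its mean convex side is a topological ball. Moreover, there is $H_* = H_*(\Om) > 0$ such that $\Sigma$ is a disk whenever $H < H_*$.
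\end{thm}

This should be compared with the theorem of Cheng~\cite{Cheng1} which, building on Struwe's work~\cite{Struwe88}, gives a branched immersed disk for each $H < \min H_{\pOm}$. Theorem~\ref{thm:main-2} removes the upper bound on $H$ and yields an embedded surface. We do not know whether $\Sigma$ can always be taken to be a disk when $H \geq H_*$.

To make the statements precise, let $h$ be a smooth function on $\RR^3$ and let $\theta \in (0, \pi)$. An \emph{$(h, \theta)$-surface} is a non-empty compact surface $\Sigma$ with a smooth immersion $x: (\Sigma, \pS) \to (\oOm, \pOm)$ and a unit normal $\nu$ such that, with $A = d\nu$,
\begin{equation}\label{eq:capillary}
\tr A = h \ \text{ on } \Sigma, \qquad \ip{\nu}{N} = -\cos\theta \ \text{ on } \pS.
\end{equation}
Thus the unit sphere has mean curvature $2$ with respect to its outward normal. We call $\Sigma$ \emph{properly embedded} if $x$ is injective and $x^{-1}(\pOm) = \pS$. The equations~\eqref{eq:capillary} characterize the critical points of the energy
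\begin{equation}\label{eq:F}
F(E) = P(E; \Om) - \cos\theta\, \cH^2(\partial^* E \cap \pOm) - \int_E h,
\end{equation}
defined for sets $E \subseteq \Om$ of finite perimeter. The Morse index refers to this energy, with no volume constraint, and \emph{stable} means index zero. The topological conclusions above come from the following statement.

\begin{thm}\label{thm:topology}
Let $\Sigma$ be a connected $(H, \theta)$-surface with non-empty boundary and index at most $1$, where $H$ is a constant.
\begin{enumerate}
\item[(a)] If $H = 0$ and $\Om$ is strictly mean convex, then $\Sigma$ is a disk. If in addition $\Sigma$ is stable, then it is properly embedded.
\item[(b)] If $H > 0$, $\theta = \pi/2$, $\Om$ is strictly convex and $\Sigma$ is properly embedded, then the region on the mean convex side of $\Sigma$ is a ball, and $\Sigma$ has genus zero and at most three boundary components.
\end{enumerate}
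\end{thm}

\vskip 1em
Earlier existence results follow two lines. The mapping approach begins with Struwe~\cite{Struwe84, Struwe88}. It was developed by Cheng~\cite{Cheng1, Cheng2} and recently extended to arbitrary codimension by Gao and Zhu~\cite{GZ}, again for almost every value of a scaling parameter. It fixes the topology but does not give embeddedness. The other line uses geometric measure theory. Sun, Wang and Zhou~\cite{SWZ} constructed free boundary surfaces of prescribed mean curvature. Capillary surfaces were constructed by Li, Zhou and Zhu~\cite{LZZ} and, in the minimal case, by De Masi and De Philippis~\cite{DMDP}. These surfaces may touch themselves or the wall, and their topology is not controlled. We use~\cite{SWZ, LZZ} as our starting point. Restricting to an isotopy class, as in~\cite{GJ, SSWZ}, runs into a loss of regularity when $H \neq 0$; see Sarnataro and Stryker~\cite{SS}. For large $H$, embedded disks have been obtained by perturbation~\cite{Fall}.

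The topology of stable or index one surfaces with boundary has been bounded by Ros and Vergasta~\cite{RV}, Ros~\cite{Ros08}, Nunes~\cite{Nunes}, Ambrozio, Carlotto and Sharp~\cite{ACS}, and de Carvalho and Santos~\cite{dCS}. The capillary case was treated by Longa~\cite{Longa} and by Hong and Saturnino~\cite{HS}. For index one surfaces in a general domain, these bounds leave several topological types open.

\subsection*{Outline of proofs}
Following Ros~\cite{Ros06, Ros08}, one can test the second variation with the Euclidean coordinates of a harmonic vector field $V$ on $\Sigma$. To contradict index one, the coordinates must be orthogonal to the first eigenfunction. These are three linear conditions, so the method gives no information when the first Betti number is small. We instead place $\RR^3$ in $\RR^4$, choose a point $a \in \RR^4 \setminus \RR^3$, and reflect $V(x)$ across the hyperplane orthogonal to $x - a$. If $V$ is harmonic with respect to the weight $|x - a|^{-2}$, the reflection reverses the sign of the term $(\Div V)^2$ in Ros' formula. The four parameters in $a$ can then be used to meet the four orthogonality conditions, in the spirit of Hersch's balancing argument~\cite{Hersch}. One non-zero cohomology class is therefore enough. When $H > 0$ there is a further term with no sign. Reilly's formula~\cite{Reilly} in the enclosed region bounds it by exactly the amount gained from the reflection.

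To apply Theorem~\ref{thm:topology} we need an embedded surface of index at most one. If a stable surface exists, part (a) already finishes the proof of Theorem~\ref{thm:main-1}. If none exists, we show that pushing the min-max region inward or outward gives sets that can be joined to $\emptyset$ and to $\Om$, respectively, strictly below the mountain pass level. A second unstable direction would join these two sets below that level, which is impossible. So would competitors of lower energy in arbitrarily small balls. Hence the min-max region is a local minimizer near each point, and embeddedness follows from the regularity theory for minimizers. The use of an optimal sweepout to bound the index goes back to Marques and Neves~\cite{MN} and Zhou~\cite{Zhou}. Bellettini and Workman~\cite{BW} used one to exclude self-touching of closed constant mean curvature hypersurfaces under positive Ricci curvature.

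\subsection*{Organization}
Section~\ref{sec:functional} collects the properties of $F$ that we need. Theorem~\ref{thm:topology} is proved in Section~\ref{sec:index}. Section~\ref{sec:mountain} studies critical points at the mountain pass level and ends with the proof of Theorem~\ref{thm:main-1}. Section~\ref{sec:limit} contains a compactness lemma and the proof of Theorem~\ref{thm:main-2}.

\section{The capillary functional}\label{sec:functional}

\subsection{Second variation}
Let $\Sigma$ be an $(h, \theta)$-surface. We write $D$ for the Euclidean derivative, $\nabla$ for the connection of $\Sigma$ and $K$ for its Gauss curvature. Along $\pS$, let $T$ be the unit tangent, $\eta$ the outward conormal and $k_g = \ip{D_T\eta}{T}$ the geodesic curvature. Then
\[
N = \sin\theta\, \eta - \cos\theta\, \nu,
\]
and $\overline\nu = \cos\theta\, \eta + \sin\theta\, \nu$ is tangent to the wall. The second variation of the energy, for a deformation with normal speed $f$, is (see~\cite{RS, SWZ})
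\begin{equation}\label{eq:Q}
Q(f) = \int_\Sigma |\nabla f|^2 - (|A|^2 + D_\nu h) f^2 - \int_{\pS} q f^2, \qquad q = \frac{\II(\overline\nu, \overline\nu)}{\sin\theta} + \cot\theta\, A(\eta, \eta).
\end{equation}
Since $\II(T, T) = \sin\theta\, k_g - \cos\theta\, A(T, T)$, we have
\begin{equation}\label{eq:q}
q + k_g = \frac{H_{\pOm} + h\cos\theta}{\sin\theta}.
\end{equation}
The index of $\Sigma$ is the index of $Q$ on $C^\infty(\Sigma)$. For a vector-valued function $X$, we let $Q(X)$ be the sum of $Q$ over its components.

\subsection{Sets of finite perimeter}\label{subsec:sets}
The functional $F$ will be used in two settings.
\begin{enumerate}
\item[(M)] $\Om$ is strictly mean convex, $h = 0$ and $\theta \in (0, \pi/2)$.
\item[(C)] $\Om$ is strictly convex and $\theta = \pi/2$. On $\oOm$ we have $h > 0$ and $|Dh| < h^2/2$, and $h$ is not identically equal to $H_{\pOm}$ on the wall.
\end{enumerate}
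In setting (C) every $(h, \theta)$-surface has $Q(1) < 0$, because $|A|^2 \geq h^2/2$. So none is stable. In setting (M) every component of a $(0, \theta)$-surface has non-empty boundary, and no interior point lies on the wall, by the maximum principle. In both settings $\RR^3 \setminus \oOm$ is connected, since a bounded component would give a point with $H_{\pOm} < 0$.

Sets are identified up to null sets and carry the $L^1$ topology. The functional $F$ is bounded below and lower semicontinuous, and its sublevel sets are compact. The divergence theorem, applied to an extension of $N$ of length at most one, gives $\cH^2(\partial^* E \cap \pOm) \leq P(E; \Om) + C|E|$. By the relative isoperimetric inequality, there are then $c, \delta_0 > 0$ such that
\begin{equation}\label{eq:small}
F(E) \geq c|E|^{2/3} \quad \text{and} \quad F(\Om \setminus E) \geq F(\Om) + c|E|^{2/3} \quad \text{whenever } |E| \leq \delta_0.
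\end{equation}
We write $\Sigma_E$ for the closure of $\partial^* E \cap \Om$. The next theorem combines the results of Taylor and of De Philippis and Maggi with interior regularity and Schauder estimates.

\begin{thm}[\cite{Taylor, DPM}]\label{thm:regularity}
Let $B \subseteq \RR^3$ be an open ball, and suppose $F(E) \leq F(E')$ whenever $E' \triangle E \Subset B$. Then $\Sigma_E \cap B$ is either empty or a smooth, properly embedded surface satisfying~\eqref{eq:capillary}, with $\nu$ pointing out of $E$.
\end{thm}

\subsection{Interpolation and the mountain pass level}
The following lemma is a simple version of the interpolation results of min-max theory; compare~\cite{Pitts, CL}.

\begin{lemm}\label{lemm:interpolation}
For every $\ep > 0$ there is $\delta > 0$ with the following property. If $|E \triangle E'| < \delta$, then there is a continuous path $(E_t)$ from $E$ to $E'$ such that $t \mapsto P(E_t; \Om)$ is continuous and $F(E_t) \leq \max\{F(E), F(E')\} + \ep$.
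\end{lemm}
\begin{proof}
Take a grid of cubes with side $r$. After a translation, we may assume by Fubini's theorem that its faces meet $\partial^* E \cup \partial^* E' \cup \pOm$ in an $\cH^2$-null set, and meet $E \triangle E'$ in a set of area at most $3\delta/r$. Let $C_1, \dots, C_m$ be the open cubes meeting $\oOm$, and let $F(E; C_i)$ be the contribution of $C_i$ to $F(E)$. Order the cubes so that $F(E'; C_i) - F(E; C_i)$ is non-decreasing in $i$. Let $Z_i$ agree with $E'$ on the first $i$ cubes and with $E$ on the others. The sum $\sum_j F(Z_i; C_j)$ is a convex function of $i$, so
\[
F(Z_i) \leq \max\{F(E), F(E')\} + 3\delta/r.
\]
Since $Z_{i-1} \setminus C_i = Z_i \setminus C_i$, it remains to join $Z \in \{Z_{i-1}, Z_i\}$ to $Z \setminus C_i$. We use the path $t \mapsto Z \setminus (C_i \cap \{\ip{x}{v} < t\})$. Along it $F \leq F(Z) + Cr^2$, with $C$ depending only on $\Om$ and $h$. The relative perimeter is continuous in $t$ if the unit vector $v$ is chosen so that every plane orthogonal to $v$ meets $\partial^* Z \cup \partial C_i$ in a null set. This excludes only countably many $v$. Finally, choose $r$ and then $\delta$ so that $Cr^2 + 3\delta/r < \ep$.
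\end{proof}

A \emph{sweepout} is a continuous path $(E_t)_{t \in [0, 1]}$ with $E_0 = \emptyset$ and $E_1 = \Om$. The mountain pass level is
\[
\omega = \inf_{(E_t)} \sup_t F(E_t).
\]
It is finite, and $\omega > \max\{F(\emptyset), F(\Om)\}$ by~\eqref{eq:small}. We write $E \sim E'$ if $E$ and $E'$ are joined by a continuous path on which $\sup F < \omega$. This is an equivalence relation on $\{F < \omega\}$, and by definition
\begin{equation}\label{eq:not-equivalent}
\emptyset \not\sim \Om.
\end{equation}
By Lemma~\ref{lemm:interpolation}, for each $\ep > 0$ there is $\delta > 0$ such that
\begin{equation}\label{eq:near}
F(E), F(E') \leq \omega - \ep \ \text{ and } \ |E \triangle E'| < \delta \quad \Longrightarrow \quad E \sim E'.
\end{equation}

\section{Index and topology}\label{sec:index}
In this section $\Sigma$ is a connected $(H, \theta)$-surface with non-empty boundary, $H$ is constant, and $H\cos\theta = 0$. We call a smooth tangent vector field $V$ on $\Sigma$ \emph{admissible} if its dual one-form is closed and $\ip{V}{\eta} = 0$ on $\pS$. Its cohomology class is denoted by $[V] \in H^1(\Sigma; \RR)$. For admissible $V$, integrating the identity $\Div(\nabla_V V - (\Div V)V) = |\nabla V|^2 - (\Div V)^2 + K|V|^2$ gives
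\begin{equation}\label{eq:bochner}
\int_\Sigma |\nabla V|^2 = \int_\Sigma (\Div V)^2 - K|V|^2 - \int_{\pS} k_g |V|^2.
\end{equation}
We also set
\begin{equation}\label{eq:R}
R(V) = \int_\Sigma (\Div V)^2 + H^2|V|^2 - H A(V, V) + \frac{1}{\sin\theta}\int_{\pS} H_{\pOm}|V|^2.
\end{equation}

\subsection{Reflected vector fields}
Identify $\RR^3$ with the hyperplane $e_4^\perp$ in $\RR^4$. Given $a \in \RR^4 \setminus \RR^3$ and an admissible $V$, define the following functions on $\Sigma$:
\begin{equation}\label{eq:X}
y = x - a, \qquad \sigma = \frac{\ip{y}{V}}{|y|^2}, \qquad X = V - 2\sigma y.
\end{equation}
The $\RR^4$-valued function $X$ is the reflection of $V$ across $y^\perp$, so $|X| = |V|$.

\begin{lemm}\label{lemm:identity}
In the above notation,
\begin{equation}\label{eq:identity}
Q(X) = 2\int_\Sigma (\Div V - 2\sigma)^2 - R(V).
\end{equation}
\end{lemm}
\begin{proof}
As an $\RR^3$-valued function, $V$ satisfies $|dV|^2 = |\nabla V|^2 + |AV|^2$. We have $|AV|^2 = HA(V, V) - K|V|^2$ by the Cayley--Hamilton theorem, and $|A|^2 = H^2 - 2K$. Together with~\eqref{eq:Q},~\eqref{eq:q} and~\eqref{eq:bochner}, these give Ros' formula
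\begin{equation}\label{eq:ros}
Q(V) = 2\int_\Sigma (\Div V)^2 - R(V).
\end{equation}
Let $\tau_1, \tau_2$ be an orthonormal tangent frame, write $\partial_j$ for the derivative along $\tau_j$, and let $Z_j = \partial_j V - 2\sigma\tau_j$. Then $\partial_j X = Z_j - 2(\partial_j\sigma) y$. Differentiating $\sigma|y|^2 = \ip{y}{V}$ gives $|y|^2\partial_j\sigma = \ip{\tau_j}{V} + \ip{y}{Z_j}$. Hence
\[
|\partial_j X|^2 = |Z_j|^2 + 4\,\partial_j\sigma\,\big(|y|^2\partial_j\sigma - \ip{y}{Z_j}\big) = |Z_j|^2 + 4\ip{\tau_j}{V}\partial_j\sigma.
\]
Summing over $j$, we get
\[
|dX|^2 = |dV|^2 - 4\sigma\Div V + 8\sigma^2 + 4\ip{V}{\nabla\sigma}.
\]
We integrate the last term by parts. There is no boundary term because $\ip{V}{\eta} = 0$. Since $|X| = |V|$, it follows that $Q(X) = Q(V) + 8\int_\Sigma (\sigma^2 - \sigma\Div V)$. With~\eqref{eq:ros}, this is~\eqref{eq:identity}.
\end{proof}

\begin{prop}\label{prop:balancing}
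Let $\alpha \in H^1(\Sigma; \RR)$ be non-zero. Suppose there is $c > 0$ such that $R(V) \geq c\|V\|_2^2$ for every admissible $V$ with $[V] = \alpha$. Then $\Sigma$ has index at least $2$.
\end{prop}
\begin{proof}
Fix a vector field $V_0$ dual to a closed form in the class $\alpha$. For $a$ in the half-space $\RR^4_+ = \{a_4 > 0\}$, solve the Neumann problem
\[
\Div\big(|y|^{-2}(V_0 + \nabla u)\big) = 0 \ \text{ on } \Sigma, \qquad \ip{V_0 + \nabla u}{\eta} = 0 \ \text{ on } \pS.
\]
The field $V_a = V_0 + \nabla u$ is unique and depends continuously on $a$. It is admissible, and it is non-zero because $[V_a] = \alpha$. The equation says that $\Div V_a = 2\sigma$. By Lemma~\ref{lemm:identity}, the reflected field $X_a$ satisfies
\[
Q(X_a) = -R(V_a) \leq -c\|V_a\|_2^2.
\]

Suppose the index is at most $1$. Let $\phi$ be a first eigenfunction of $Q$ with $\|\phi\|_2 = 1$ and eigenvalue $\lambda_1$. Then $Q(f) \geq -|\lambda_1|(\int_\Sigma \phi f)^2$ for all $f$. Setting $\ell(a) = \int_\Sigma \phi X_a \in \RR^4$, we obtain
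\begin{equation}\label{eq:ell}
c\|V_a\|_2^2 \leq |\lambda_1|\,|\ell(a)|^2 \quad \text{for all } a \in \RR^4_+.
\end{equation}
In particular $\ell$ has no zeros.

For $t > 1$, the closed ball with center $m = te_4$ and radius $\rho = \sqrt{t^2 - 1}$ lies in $\RR^4_+$. By Brouwer's fixed point theorem, it contains a point $a$ with
\[
a - m = \rho\,\frac{\ell(a)}{|\ell(a)|}.
\]
Taking squared norms in $x - m = y + (a - m)$ gives $2\ip{y}{a - m} = 1 + |x|^2 - |y|^2$. Since $\ip{V_a}{m} = 0$, we find
\[
\ip{X_a}{a - m} = \ip{V_a}{a} - \sigma(1 + |x|^2 - |y|^2) = \ip{V_a}{x} - \tfrac12(1 + |x|^2)\Div V_a.
\]
Multiplying by $\phi$ and integrating by parts,
\[
\rho\,|\ell(a)| = \int_\Sigma \phi\ip{V_a}{x} + \tfrac12\big\langle V_a, \nabla\big((1 + |x|^2)\phi\big)\big\rangle \leq C\|V_a\|_2,
\]
where $C$ does not depend on $t$. For large $t$ this contradicts~\eqref{eq:ell}.
\end{proof}

\subsection{Minimal surfaces}
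\begin{proof}[Proof of Theorem~\ref{thm:topology}(a)]
We claim that $R(V) \geq c\|V\|_2^2$ for some $c > 0$ and all admissible $V$. If not, there are admissible $V_k$ with $\|V_k\|_2 = 1$ and $R(V_k) \to 0$. As $H = 0$ and $H_{\pOm} > 0$, we have $\Div V_k \to 0$ in $L^2(\Sigma)$ and $V_k \to 0$ in $L^2(\pS)$. By~\eqref{eq:bochner} the sequence is bounded in $W^{1, 2}$. A subsequence therefore converges in $L^2$ to a non-zero field which is closed, divergence free and has zero trace. Its extension by zero to a slightly larger surface is weakly closed and divergence free, so it is dual to the real part of a holomorphic one-form. This form vanishes on an open set, hence everywhere, which is a contradiction. Proposition~\ref{prop:balancing} now gives $H^1(\Sigma; \RR) = 0$, so $\Sigma$ is a disk.

Next suppose that $\Sigma$ is stable. For a smooth function $u$ with $\partial_\eta u = 0$, apply Lemma~\ref{lemm:identity} to $V = \nabla u$. With
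\[
L_a u = |y|^4\Div(|y|^{-4}\nabla u) = \Delta u - 4\sigma,
\]
we obtain
\[
0 \leq Q(X) \leq \int_\Sigma 2(\Delta u - 2\sigma)^2 - (\Delta u)^2 = \int_\Sigma (L_a u)^2 - 8\sigma^2.
\]
Hence $4\|\sigma\|_2 \leq \sqrt2\,\|L_a u\|_2$, and
\begin{equation}\label{eq:drift}
\|\Delta u\|_2 \leq 3\|L_a u\|_2 \quad \text{for all } a \in \RR^4_+.
\end{equation}

Assume that $x(z_1) = x(z_2) = p$ with $z_1 \neq z_2$, and take $a = p + \ep e_4$. The operator $-L_a$ with Neumann conditions is self-adjoint with respect to the weight $|y|^{-4} = (|x - p|^2 + \ep^2)^{-2}$. Let $\mu_\ep$ be its first positive eigenvalue. Choose cut-off functions $\chi_1, \chi_2$ with disjoint supports, such that $\chi_i = 1$ near $z_i$ and $\nabla\chi_i = 0$ near the finite set $x^{-1}(p)$. As $\ep \to 0$, the integral $\int |y|^{-4}|\nabla\chi_i|^2$ stays bounded, while $\int |y|^{-4}\chi_i^2 \to \infty$. Thus $\mu_\ep \to 0$.

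An eigenfunction $u$ for $\mu_\ep$ changes sign. By the $W^{2, 2}$-estimate for the Neumann problem, the embedding $W^{2, 2} \subseteq C^0$ and~\eqref{eq:drift},
\[
\|u\|_2 \leq C\osc u \leq C'\|\Delta u\|_2 \leq 3C'\mu_\ep\|u\|_2,
\]
with $C'$ independent of $\ep$. This is false for small $\ep$, so $x$ is injective. Interior points avoid the wall by the maximum principle.
\end{proof}

\subsection{Surfaces with positive mean curvature}
Now let $\Sigma$ be as in Theorem~\ref{thm:topology}(b). It divides $\Om$ into two components. Let $U$ be the one out of which $\nu$ points, and let $W = \partial U \cap \pOm$. The faces $\Sigma$ and $W$ of $\overline U$ meet at a right angle.

\begin{lemm}\label{lemm:reilly}
If $V$ is admissible and $[V]$ is the restriction of a class in $H^1(\overline U; \RR)$, then
\[
H\int_\Sigma A(V, V) \leq \int_\Sigma (\Div V)^2.
\]
\end{lemm}
\begin{proof}
Call a vector field $Y$ on $\overline U$ an \emph{extension} of $V$ if $\ip{Y}{N} = 0$ on $W$ and $Y = V + f\nu$ on $\Sigma$ for some function $f$. For a smooth extension, we apply the divergence theorem to $(\Div Y)Y - D_Y Y$. The outward normal component of this field is $\II(Y, Y)$ on $W$, and $f\Div V + Hf^2 - \ip{V}{\nabla f} + A(V, V)$ on $\Sigma$. Using $\ip{V}{\eta} = 0$ to integrate by parts on $\Sigma$, we get Reilly's formula
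\begin{equation}\label{eq:reilly}
\int_U (\Div Y)^2 - \tr\big((DY)^2\big) = \int_\Sigma 2f\Div V + Hf^2 + A(V, V) + \int_W \II(Y, Y).
\end{equation}

By the assumption on $[V]$, there is a smooth curl-free field $Y_0$ on $\overline U$ whose part tangent to $\Sigma$ is $V$. Along $\pS$ we have $\ip{Y_0}{N} = \ip{V}{\eta} = 0$. Take a collar $W \times (-\ep, 0]$ of $W$ in $\overline U$, with coordinate $s$, such that $\partial_s$ equals $N$ on $W$ and is tangent to $\Sigma$. The function $s\ip{Y_0}{N}|_W$ vanishes on $\Sigma$. We cut it off in $s$ and subtract its gradient from $Y_0$. After this, $Y_0$ is a curl-free extension of $V$.

Let $v$ be the weak solution of
\[
\Delta v = -\Div Y_0 \ \text{ in } U, \qquad v = 0 \ \text{ on } \Sigma, \qquad D_N v = 0 \ \text{ on } W.
\]
Double $U$ across $W$ in Fermi coordinates. The doubled metric is Lipschitz. The doubled boundary is $C^2$, because $\Sigma$ meets $W$ orthogonally. The even extension of $v$ solves a Dirichlet problem on the double, so $v \in W^{2, 2}(U)$ by~\cite[Theorem 8.12]{GT}. Thus $Y = Y_0 + Dv$ is an extension of class $W^{1, 2}$, with $\Div Y = 0$ and $DY$ symmetric.

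This $Y$ is a $W^{1, 2}$-limit of smooth extensions. Indeed, in a local frame adapted to the faces and containing $\partial_s$, the conditions on $Y - Y_0$ say that certain components vanish on certain faces, and each component can be approximated separately. Hence~\eqref{eq:reilly} holds for $Y$. Its left-hand side is $-\int_U |DY|^2 \leq 0$, and $\II > 0$. Therefore
\[
H\int_\Sigma A(V, V) \leq -\int_\Sigma \big(2Hf\Div V + H^2f^2\big) \leq \int_\Sigma (\Div V)^2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:topology}(b)]
By Lemma~\ref{lemm:reilly}, $R(V) \geq H^2\|V\|_2^2$ whenever $[V]$ comes from $\overline U$. By Proposition~\ref{prop:balancing}, the restriction map $H^1(\overline U; \RR) \to H^1(\Sigma; \RR)$ is zero. This map is also injective, by the Mayer--Vietoris sequence of the contractible set $\oOm$ cut along $\Sigma$. So $H^1(\overline U; \RR) = 0$. The first Betti number of a compact region in $\RR^3$ equals the genus of its boundary, so the connected surface $\partial U$ is a sphere. Hence $\Sigma$ has genus zero, and $\overline U$ is a ball by Alexander's theorem.

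We bound the number $b$ of boundary components as in~\cite{RV}. Embed $\Sigma$ conformally in $S^2$. By~\cite{Hersch}, after a M\"obius transformation the three coordinates of the embedding are orthogonal to the first eigenfunction of $Q$. Then $Q$ is non-negative on each of them. Their total Dirichlet integral is less than $8\pi$, and $q = \II(\nu, \nu) > 0$. So, by the Gauss--Bonnet formula and $k_g = \II(T, T) > 0$,
\[
8\pi > \int_\Sigma |A|^2 = H^2|\Sigma| + 4\pi(b - 2) + 2\int_{\pS} k_g > 4\pi(b - 2).
\]
Thus $b \leq 3$.
\end{proof}

\section{Critical points at the mountain pass level}\label{sec:mountain}
Throughout this section we are in setting (M) or (C) of Section~\ref{subsec:sets}.

\subsection{Drops}
The next definition allows a region to touch itself from the outside, and to touch the wall tangentially.

\begin{defi}\label{defi:drop}
A \emph{drop} is a compact three-manifold with corners $\hU$, whose boundary consists of two faces $\Sigma$ and $\hW$ meeting along $\pS = \partial\hW$, together with an immersion $x: \hU \to \oOm$ such that
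\begin{enumerate}
\item[(i)] $x$ is injective on the interior of $\hU$, and $x(\hW) \subseteq \pOm$;
\item[(ii)] $x|_\Sigma$ is an $(h, \theta)$-surface with respect to the outward normal of $\hU$.
\end{enumerate}
We allow $\hW$ to be empty, and we write $U$ for the image of the interior of $\hU$. The \emph{energy} of the drop is $|\Sigma| - \cos\theta\,|\hW| - \int_U h$.
\end{defi}

We next state the min-max theorems that we use. They concern sweepouts for which the varifolds $|\partial^* E_t \cap \Om|$ also vary continuously. By Reshetnyak's theorem, this holds when $P(E_t; \Om)$ is continuous in $t$. Any two sweepouts are homotopic in the $L^1$ topology, since the space of sets is contractible. So Lemma~\ref{lemm:interpolation} shows that the one-parameter width in~\cite{LZZ, SWZ} agrees with $\omega$. The hypothesis of those theorems, that the width exceeds the energy of the endpoints, follows from~\eqref{eq:small}.

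An immersed surface is \emph{almost properly embedded} if it is locally a finite union of embedded sheets, each lying on one side of every other. The sheets may touch each other and the wall.

\begin{thm}\label{thm:minmax}
\leavevmode
\begin{enumerate}
\item[(a)] \emph{(\cite[Theorem 2.7]{LZZ}; see also~\cite{DMDP}.)} In setting \emph{(M)}, there is a varifold $\bV$ in $\oOm$ with total mass $\omega + \cos\theta\,|\pOm|$ which is stationary for vector fields tangent to $\pOm$. Its restriction to $\Om$ is induced, with positive integer multiplicities, by an almost properly embedded $(0, \theta)$-surface.
\item[(b)] \emph{(\cite[Section 3]{SWZ}.)} In setting \emph{(C)}, suppose that $h$ is a Morse function and that $0$ is a regular value of $H_{\pOm} - h$ on $\pOm$. Then there is a set $U$ with $F(U) = \omega$ whose relative boundary, oriented by the outward normal, is an almost properly embedded $(h, \frac\pi2)$-surface. Its touching set has zero area.
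\end{enumerate}
\end{thm}

Part (a) is stated in~\cite{LZZ} for the functional $G \mapsto F(\Om \setminus G) + \cos\theta\,|\pOm|$, which is the mass of the varifold $|\partial^* G \cap \Om| + \cos\theta\,|\partial^* G \cap \pOm|$. The stationarity of $\bV$ comes from the pull-tight step of that construction. The condition $(\star)$ of~\cite{LZZ}, which limits touching with the wall, holds for minimal surfaces by strict mean convexity.

\begin{prop}\label{prop:drop}
Under the hypotheses of either part of Theorem~\ref{thm:minmax}, there is a drop with energy at most $\omega$.
\end{prop}
\begin{proof}
We start with setting (C). The sheets through a point $p$ do not cross, so they are graphs over a common tangent plane or half-plane. The set $U$ occupies alternate layers between them. A layer of $U$ cannot be pinched at $p$ between two sheets. Otherwise its thickness $v \geq 0$ would vanish at $p$ together with its gradient, so its Hessian at $p$ would be non-negative, even if $p \in \pOm$. But the equation gives $\Delta v(p) = -2h(p) < 0$. Nor can a layer be pinched between the wall and a sheet tangent to it, since then $\Delta v(p) = -h(p) - H_{\pOm}(p) < 0$. Hence, near $p$, the set $U$ is the disjoint union of the inner sides of at most two sheets. Its intrinsic metric completion is then a drop, with energy $F(U) = \omega$.

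In setting (M), the maximum principle lets us write the restriction of $\bV$ to $\Om$ as $\sum m_i|\Sigma_i|$, where the $\Sigma_i$ are connected $(0, \theta)$-surfaces with disjoint, embedded interiors. We test stationarity with a field equal to $d\,Dd$ near the wall, where $d$ is the distance to $\pOm$. This shows that the rest of $\bV$ is tangent to the wall, so it is given by a measure $\mu$ on $\pOm$. Since $\eta = \sin\theta\,N + \cos\theta\,\overline\nu$, stationarity now reads
\begin{equation}\label{eq:wall}
\int \Div_{\pOm} Y\,d\mu = -\cos\theta\sum_i m_i\int_{\pS_i}\ip{Y}{\overline\nu} \quad \text{for all } Y \text{ tangent to } \pOm.
\end{equation}
Consider the vector-valued measure
\[
\xi = \sum_i m_i\,\nu\,\cH^2|_{\Sigma_i} - \frac{1}{\cos\theta}\,N\mu.
\]
For any smooth field $Z$ on $\RR^3$ we have $\ip{\curl Z}{N} = \Div_{\pOm}(Z \times N)$. By Stokes' theorem and~\eqref{eq:wall},
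\[
\int\ip{\curl Z}{d\xi} = \sum_i m_i\int_{\pS_i}\ip{Z}{\nu \times \eta + N \times \overline\nu} = 0.
\]
Thus $\xi = Dn$ for a function $n$ of bounded variation, which we may take to vanish on the connected set $\RR^3 \setminus \oOm$. In $\Om$, this function is locally constant away from the $\Sigma_i$, and it increases by $m_i$ across $\Sigma_i$ in the direction of $\nu$. Its trace on the wall is the density of $\mu/\cos\theta$, which is non-negative.

At a contact point, $\nu$ points out of the acute angle between a sheet and the wall. Consider the sheet closest to the wall on its acute side. Then $n \geq 0$ between that sheet and the wall, so $n \geq 1$ on the other side of the sheet. Let $G \subseteq \Om$ be the set where $n$ is maximal, so that $n \geq 1$ on $G$. The relative boundary of $G$ is a non-empty union of some of the $\Sigma_i$, with $\nu$ pointing into $G$, and
\[
P(G; \Om) + \cos\theta\,\cH^2(\partial^* G \cap \pOm) \leq \|\bV\|(\oOm).
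\]
So $U = \Om \setminus \overline G$ satisfies $F(U) \leq \omega$. Adjacent sheets of $\Sigma_U$ have opposite co-orientations, so by~\eqref{eq:capillary} they cannot have the same tangent half-plane at a contact point. Near such a point, $U$ therefore consists of one or two disjoint wedges with opening $\theta$. Its metric completion is a drop with energy $F(U)$.
\end{proof}

\subsection{Deformations of a drop}
Fix a drop. We extend $\hU$ slightly across $\Sigma$, and extend $x$ to an immersion into $\RR^3$ that maps the extended face $\hW$ into the wall. Choose a collar $\Sigma \times (-t_0, t_0)$ in which $\hU$ is given by $t \leq 0$, with $\ip{\partial_t}{\nu} = 1$ along $\Sigma$. For small $f \in C^\infty(\Sigma)$, let $\hU_f$ be the manifold obtained by replacing $\{t \leq 0\}$ with $\{t \leq f\}$, and call its faces $\Sigma_f$ and $\hW_f$. We set
\[
\cF(f) = |\Sigma_f| - \cos\theta\,|\hW_f| - \int_{\hU_f} h \circ x, \qquad U_f = x(\hU_f) \cap \Om.
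\]
The set $U_f$ depends continuously on $f$. Uniformly for $f$ in bounded subsets of a finite-dimensional space, we have
\begin{equation}\label{eq:taylor}
\cF(sf) = \cF(0) + \tfrac12 s^2 Q(f) + O(s^3).
\end{equation}
The deformed drop may overlap itself or leave $\Om$. The next lemma shows that discarding the excess does not increase the energy.

\begin{lemm}\label{lemm:truncate}
If $\|f\|_\infty$ is small enough, then $F(U_f) \leq \cF(f)$.
\end{lemm}
\begin{proof}
Let $n(p)$ be the number of preimages of $p$ in $\hU_f$. Then $n$ has bounded variation, and $|Dn|(\RR^3 \setminus \pOm) \leq |\Sigma_f|$. The integral over $\pOm$ of its inner trace is at least $|\hW_f|$. Outside $\oOm$, the support of $n$ has small volume, so the relative isoperimetric inequality gives $|Dn|(\RR^3 \setminus \oOm) \geq \int_{\RR^3 \setminus \oOm} hn$. As $\cos\theta \geq 0$, the coarea formula yields
\[
\cF(f) \geq \sum_{j \geq 1} F(\{n \geq j\} \cap \Om).
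\]
The first term is $F(U_f)$. The sets with $j \geq 2$ lie in the image of $\{0 \leq t \leq f\}$, so they have small volume. By~\eqref{eq:small}, their energies are non-negative.
\end{proof}

\begin{lemm}\label{lemm:barrier}
Suppose that no $(h, \theta)$-surface is stable and that $\cF(0) \leq \omega$. Then there is a positive function $\phi$ on $\Sigma$ with $Q(\phi) < 0$ such that $U_{-s\phi} \sim \emptyset$ and $U_{s\phi} \sim \Om$ for all small $s > 0$.
\end{lemm}
\begin{proof}
\noindent\textbf{Step 1: Strict barriers.}
On each component of $\Sigma$, minimize $Q(f)$ subject to $\int_\Sigma f^2 + \int_{\pS} f^2 = 1$. The minimum $\lambda$ is negative. It is attained by a smooth function $\phi > 0$ with
\[
-\Delta\phi - (|A|^2 + D_\nu h)\phi = \lambda\phi \ \text{ on } \Sigma, \qquad \partial_\eta\phi - q\phi = \lambda\phi \ \text{ on } \pS.
\]
By~\eqref{eq:taylor} and Lemma~\ref{lemm:truncate}, $F(U_{s\phi}) < \omega$ for small $s \neq 0$. Let $H_s$ and $\nu_s$ be the mean curvature and the normal of $\Sigma_{s\phi}$. Linearizing~\eqref{eq:capillary} gives
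\begin{equation}\label{eq:linearized}
H_s - h = s\lambda\phi + O(s^2), \qquad \ip{\nu_s}{N} + \cos\theta = -s\lambda\phi\sin\theta + O(s^2),
\end{equation}
where the second equation holds along the boundary.

Fix a small $s > 0$. Then $H_s < h$ everywhere. Also, $\ip{\nu_s}{N} > -\cos\theta$ at every point of $\Sigma_{s\phi}$ that is mapped to the wall. At boundary points this follows from~\eqref{eq:linearized}. Interior points that are mapped to the wall stay away from $\pS$ by transversality. They are therefore close to interior points of $\Sigma$ that lie on the wall, and at those points $\nu = N$.

\vskip 2mm
\noindent\textbf{Step 2: A constrained minimizer.}
We minimize $F$ among the sets that contain $U_{s\phi}$ and are equivalent to it under $\sim$. A subsequence of a minimizing sequence converges to some $E \supseteq U_{s\phi}$. By lower semicontinuity and~\eqref{eq:near}, $E$ belongs to the same class and is a minimizer. By~\eqref{eq:near} again,
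\begin{equation}\label{eq:constrained}
F(E) \leq F(E') \quad \text{for all } E' \supseteq U_{s\phi} \text{ sufficiently close to } E.
\end{equation}

\vskip 2mm
\noindent\textbf{Step 3: Removing the constraint.}
Let $p \in \Sigma_E$. Every preimage of $p$ in $\hU_{s\phi}$ lies on $\Sigma_{s\phi}$, since otherwise $E$ would fill a relative neighborhood of $p$. So, in a small ball $B$ about $p$, the set $U_{s\phi}$ is a finite and possibly empty union of regions $O$. Each $O$ is the part of $B \cap \Om$ on the inner side of one sheet of $\Sigma_{s\phi}$. Extend this sheet slightly, and let $Y$ be the gradient of the signed distance to it. By Step 1, if $B$ is small then
\[
|Y| = 1 \ \text{ and } \ \Div Y < h \ \text{ in } B, \qquad \ip{Y}{N} > -\cos\theta \ \text{ on } B \cap \pOm.
\]
Suppose $E' \triangle E \Subset B$, and let $G = O \setminus E'$, so that $G \Subset B$. Inside $\Om$, the outward normal of $G$ equals $Y$ almost everywhere on $\partial^* G \setminus \partial^* E'$. The divergence theorem gives
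\[
F(E' \cup G) - F(E') \leq \int_G (\Div Y - h) - \int_{\partial^* G \cap \pOm}\big(\ip{Y}{N} + \cos\theta\big) \leq 0.
\]
Adding the regions $O$ one at a time and then using~\eqref{eq:constrained}, we get $F(E') \geq F(E' \cup U_{s\phi}) \geq F(E)$. By Theorem~\ref{thm:regularity}, $\Sigma_E$ is either empty or a properly embedded $(h, \theta)$-surface.

In fact no sheet of $\Sigma_{s\phi}$ passes through $p$. If one did and $p \in \Om$, the inclusion $O \subseteq E$ would force $H_s \geq h$ at $p$. If $p \in \pOm$, the tangent cone of $O$ would be a half-space or a wedge with opening greater than $\theta$, while that of $E$ is a wedge with opening $\theta$. Thus $\Sigma_E$ is disjoint from $x(\hU_{s\phi})$, and~\eqref{eq:constrained} shows that $\Sigma_E$ is stable. By hypothesis it must be empty. Hence $E = \Om$, and $U_{s\phi} \sim \Om$.

For the other side, the surface $\Sigma_{-s\phi}$ is properly embedded, and~\eqref{eq:linearized} gives the opposite strict inequalities on it. Passing to complements replaces $(h, \theta)$ by $(-h, \pi - \theta)$ and changes the energy by a constant. Steps 2 and 3, applied to $\Om \setminus U_{-s\phi}$, then give $U_{-s\phi} \sim \emptyset$.
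\end{proof}

\subsection{Index and embeddedness}
\begin{prop}\label{prop:embedded}
Suppose that no $(h, \theta)$-surface is stable. Then every drop with energy at most $\omega$ has energy exactly $\omega$. Its face $\Sigma$ is connected, has index $1$ and is properly embedded.
\end{prop}
\begin{proof}
Let $\phi$ be given by Lemma~\ref{lemm:barrier}. By~\eqref{eq:not-equivalent},
\begin{equation}\label{eq:separated}
U_{-s\phi} \not\sim U_{s\phi} \quad \text{for all small } s > 0.
\end{equation}
If $\cF(0) < \omega$, the path $s \mapsto U_{s\phi}$ would contradict this. So $\cF(0) = \omega$.

\vskip 2mm
\noindent\textbf{Step 1: The index.}
If the index is at least $2$, there is a function $\psi$ with $Q(\psi) < 0$ which is $Q$-orthogonal to $\phi$. By~\eqref{eq:taylor} and Lemma~\ref{lemm:truncate}, the path $\tau \mapsto U_{s(\cos\tau\,\phi + \sin\tau\,\psi)}$, $\tau \in [0, \pi]$, contradicts~\eqref{eq:separated}. So the index is at most $1$. Every component of $\Sigma$ is unstable, so $\Sigma$ is connected and has index $1$.

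\vskip 2mm
\noindent\textbf{Step 2: Local minimality.}
Let $p \in x(\Sigma)$. We claim that $U$ minimizes $F$ in some ball about $p$. Points have zero capacity in $\Sigma$. So there is a smooth $\psi$, vanishing near $x^{-1}(p)$, which is so close to $\phi$ in $W^{1, 2}$ that $Q < 0$ on the segment from $\phi$ to $\psi$. By~\eqref{eq:taylor} and Lemma~\ref{lemm:truncate}, we can fix small $s_0, r > 0$ such that $U_{\pm s_0\psi} \sim U_{\pm s_0\phi}$, and such that
\[
F(U_{s\psi}) \leq \omega \quad \text{and} \quad U_{s\psi} \cap B_r(p) = U \cap B_r(p) \qquad \text{for } |s| \leq s_0.
\]
If the claim is false, then for every $\rho < r$ there is a set $U'$ with $U' \triangle U \Subset B_\rho(p)$ and $\gamma = F(U) - F(U') > 0$. Let $U'_s$ agree with $U'$ in $B_r(p)$ and with $U_{s\psi}$ elsewhere. Then
\[
F(U'_s) = F(U_{s\psi}) - \gamma \leq \omega - \gamma \quad \text{for } |s| \leq s_0,
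\]
so $U'_{-s_0} \sim U'_{s_0}$. The numbers $F(U_{\pm s_0\psi})$ are less than $\omega$ and do not depend on $\rho$. For small $\rho$,~\eqref{eq:near} therefore gives $U'_{\pm s_0} \sim U_{\pm s_0\psi}$. This contradicts~\eqref{eq:separated}.

\vskip 2mm
\noindent\textbf{Step 3: Embeddedness.}
Let $\cT$ be the set of $z \in \Sigma$ such that either $x(z)$ has a second preimage in $\Sigma$, or $z \notin \pS$ and $x(z) \in \pOm$. This set is closed. Take $z \in \cT$ and let $p = x(z)$. Each interior preimage of $p$ contributes a half-space to the tangent cone of $U$ at $p$. Each boundary preimage contributes a wedge with opening $\theta$ and one face on the wall. These pieces have disjoint interiors.

By Step 2 and Theorem~\ref{thm:regularity}, if $p$ were in $\Sigma_U$, the tangent cone would be a single half-space when $p \in \Om$, and a single wedge when $p \in \pOm$. So $p \notin \Sigma_U$, and $U$ fills a relative neighborhood of $p$. This means that, near $p$, either two sheets coincide with opposite normals, or one sheet lies in the wall. In particular $\cT$ is open.

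In setting (M), neither alternative can hold at a point of $\pS$, because $0 < \theta < \pi/2$. In setting (C), the first alternative is impossible because $h > 0$. The second cannot hold on all of $\Sigma$, because $h \not\equiv H_{\pOm}$. Thus $\cT \neq \Sigma$ in both settings. As $\Sigma$ is connected, $\cT$ is empty.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main-1}}
Reversing $\nu$ replaces $\theta$ by $\pi - \theta$, so we may assume that we are in setting (M). If there is a stable $(0, \theta)$-surface, then each of its components is a properly embedded disk by Theorem~\ref{thm:topology}(a). Otherwise, Propositions~\ref{prop:drop} and~\ref{prop:embedded} give a connected, properly embedded $(0, \theta)$-surface with index $1$. By Theorem~\ref{thm:topology}(a), it is a disk. \qed

\section{Passage to constant mean curvature}\label{sec:limit}
In this section $\Om$ is strictly convex and $\theta = \pi/2$. Theorem~\ref{thm:minmax}(b) does not cover constant functions $h$, so we need a compactness result.

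\begin{lemm}\label{lemm:compactness}
Suppose $h_k$ converges smoothly near $\oOm$ to a constant $H \geq 0$. Let $\Sigma_k$ be connected, properly embedded $(h_k, \frac\pi2)$-surfaces with index at most $1$ and uniformly bounded area. Then, along a subsequence, the $\Sigma_k$ are diffeomorphic to a fixed surface, and they converge smoothly as immersions to an $(H, \frac\pi2)$-surface with index at most $1$.
\end{lemm}
\begin{proof}
The monotonicity formula~\cite{GJ2} gives $|\Sigma_k| \geq c$ and $|\Sigma_k \cap B_\rho(p)| \leq C\rho^2$, with constants independent of $k$, $p$ and $\rho$. The first variation formula, applied to a cut-off extension of $N$, then gives $|\pS_k \cap B_\rho(p)| \leq C\rho$. Applied to the position vector, it gives $|\Sigma_k| \leq C(|\pS_k| + |\Sigma_k|\sup_{\Om}|h_k|)$. With $\kappa > 0$ the least principal curvature of the wall, it follows that
\[
\tfrac12 H^2|\Sigma_k| + \kappa|\pS_k| \geq c' > 0 \quad \text{for large } k.
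\]

Let $\chi$ be the logarithmic cut-off function which vanishes on $B_{\rho^2}(p)$ and equals $1$ outside $B_\rho(p)$. Since $|A|^2 \geq h_k^2/2$, on $\Sigma_k$ we have
\[
Q(\chi) \leq \frac{C}{|\log\rho|} + C\rho - c' + o(1) \quad \text{as } k \to \infty,
\]
uniformly in $p$. This is negative for a fixed small $\rho$ and all large $k$. The index is at most $1$, so $\Sigma_k$ is stable in $B_{\rho^2}(p)$ for every $p$. The curvature estimates for stable free boundary surfaces with bounded area (\cite{GLZ} and~\cite[Section 2]{SWZ}) now bound $|A|$ uniformly. Together with the area bound and Schauder estimates, this gives the convergence. A subspace on which the limiting form $Q$ is negative definite remains negative for large $k$, so the index bound passes to the limit.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main-2}}
If $H_{\pOm} \equiv H$, then $\Om$ is a round ball, and a spherical cap orthogonal to the wall has all the stated properties (see~\cite{RV}). We may therefore assume that the constant function $H$ satisfies (C). We write $\omega_h$ for the mountain pass level that corresponds to $h$. Clearly $|\omega_h - \omega_{h'}| \leq |\Om|\sup_\Om|h - h'|$.

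Let $h_k = H_k + x_1/k$, where $H_k \to H$ and $H_k$ is a regular value of $H_{\pOm} - x_1/k$ on $\pOm$. For large $k$, the function $h_k$ satisfies (C) and the hypotheses of Theorem~\ref{thm:minmax}(b). There are no stable surfaces in setting (C). So Propositions~\ref{prop:drop} and~\ref{prop:embedded} give regions $U_k$ with energy $\omega_{h_k}$, bounded by connected, properly embedded surfaces $\Sigma_k$ with index $1$. Their areas $\omega_{h_k} + \int_{U_k} h_k$ are bounded, so Lemma~\ref{lemm:compactness} applies.

The sheets of the limit are locally ordered and have alternating normals, as those of $\Sigma_k$ do. Since $H > 0$, the first paragraph of the proof of Proposition~\ref{prop:drop} shows that no layer of $U_k$ is pinched in the limit. Hence the $\overline{U_k}$ converge to a drop for the constant $H$, with energy $\lim\omega_{h_k} = \omega_H$. By Proposition~\ref{prop:embedded}, its face $\Sigma$ is connected and properly embedded, and has index $1$.

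If $\pS$ were empty, the drop would be a round ball compactly contained in $\Om$, by Alexandrov's theorem. Translating it until it touches the wall would give a drop with the same energy whose face is not properly embedded. This contradicts Proposition~\ref{prop:embedded}. So $\pS \neq \emptyset$, and Theorem~\ref{thm:topology}(b) gives the topological conclusions for every $H > 0$.

Finally, suppose that the surfaces just constructed fail to be disks for a sequence of mean curvatures tending to zero. Their areas are bounded. By Lemma~\ref{lemm:compactness}, a subsequence converges to a connected $(0, \frac\pi2)$-surface which has index at most $1$ and is not a disk. This contradicts Theorem~\ref{thm:topology}(a), so $H_*$ exists. \qed

\begin{thebibliography}{99}

\bibitem{ACS} L. Ambrozio, A. Carlotto and B. Sharp, \emph{Index estimates for free boundary minimal hypersurfaces}, Math. Ann. \textbf{370} (2018).

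\bibitem{BW} C. Bellettini and M. Workman, \emph{Embeddedness of min-max CMC hypersurfaces in manifolds with positive Ricci curvature}, NoDEA Nonlinear Differential Equations Appl. \textbf{31} (2024).

\bibitem{CL} G. R. Chambers and Y. Liokumovich, \emph{Existence of minimal hypersurfaces in complete manifolds of finite volume}, Invent. Math. \textbf{219} (2020).

\bibitem{Cheng1} D. R. Cheng, \emph{Existence of free boundary disks with constant mean curvature in $\RR^3$}, arXiv:2203.16323.

\bibitem{Cheng2} D. R. Cheng, \emph{Existence of constant mean curvature disks in $\RR^3$ with capillary boundary condition}, arXiv:2310.08300.

\bibitem{dCS} A. de Carvalho and R. Santos, \emph{Topology and Dirichlet spectrum of free boundary minimal and CMC surfaces}, arXiv:2609.31304.

\bibitem{DMDP} L. De Masi and G. De Philippis, \emph{Min-max construction of minimal surfaces with a fixed angle at the boundary}, arXiv:2111.09913.

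\bibitem{DPM} G. De Philippis and F. Maggi, \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. \textbf{216} (2015).

\bibitem{Fall} M. M. Fall, \emph{Embedded disc-type surfaces with large constant mean curvature and free boundaries}, Commun. Contemp. Math. \textbf{14} (2012).

\bibitem{GZ} R. Gao and M. Zhu, \emph{Existence of disks with prescribed mean curvature and contact angle in arbitrary codimension}, arXiv:2609.28410.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GJ} M. Gr\"uter and J. Jost, \emph{On embedded minimal disks in convex bodies}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{3} (1986).

\bibitem{GJ2} M. Gr\"uter and J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986).

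\bibitem{GLZ} Q. Guang, M. Li and X. Zhou, \emph{Curvature estimates for stable free boundary minimal hypersurfaces}, J. Reine Angew. Math. \textbf{759} (2020).

\bibitem{Hersch} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970).

\bibitem{HS} H. Hong and A. B. Saturnino, \emph{Capillary surfaces: stability, index and curvature estimates}, arXiv:2105.12662.

\bibitem{LZZ} C. Li, X. Zhou and J. J. Zhu, \emph{Min-max theory for capillary surfaces}, arXiv:2111.09924.

\bibitem{Longa} E. Longa, \emph{Low index capillary minimal surfaces in Riemannian $3$-manifolds}, arXiv:2104.05148.

\bibitem{MN} F. C. Marques and A. Neves, \emph{Rigidity of min-max minimal spheres in three-manifolds}, Duke Math. J. \textbf{161} (2012).

\bibitem{Nunes} I. Nunes, \emph{On stable constant mean curvature surfaces with free boundary}, arXiv:1605.09625.

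\bibitem{Pitts} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem{Reilly} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977).

\bibitem{Ros06} A. Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. \textbf{74} (2006).

\bibitem{Ros08} A. Ros, \emph{Stability of minimal and constant mean curvature surfaces with free boundary}, Mat. Contemp. \textbf{35} (2008).

\bibitem{RS} A. Ros and R. Souam, \emph{On stability of capillary surfaces in a ball}, Pacific J. Math. \textbf{178} (1997).

\bibitem{RV} A. Ros and E. Vergasta, \emph{Stability for hypersurfaces of constant mean curvature with free boundary}, Geom. Dedicata \textbf{56} (1995).

\bibitem{SS} L. Sarnataro and D. Stryker, \emph{Optimal regularity for minimizers of the prescribed mean curvature functional over isotopies}, arXiv:2304.02722.

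\bibitem{SSWZ} L. Sarnataro, D. Stryker, Z. Wang and X. Zhou, \emph{Existence of free boundary minimal disks in convex regions}, arXiv:2606.02396.

\bibitem{Struwe84} M. Struwe, \emph{On a free boundary problem for minimal surfaces}, Invent. Math. \textbf{75} (1984).

\bibitem{Struwe88} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. \textbf{160} (1988).

\bibitem{SWZ} A. Sun, Z. Wang and X. Zhou, \emph{Multiplicity one for min-max theory in compact manifolds with boundary and its applications}, arXiv:2011.04136.

\bibitem{Taylor} J. E. Taylor, \emph{Boundary regularity for solutions to various capillarity and free boundary problems}, Comm. Partial Differential Equations \textbf{2} (1977).

\bibitem{Zhou} X. Zhou, \emph{Min-max minimal hypersurface in $(M^{n+1}, g)$ with $\mathrm{Ric} > 0$ and $2 \leq n \leq 6$}, J. Differential Geom. \textbf{100} (2015).

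\end{thebibliography}
\end{document}
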